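\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\tO}{\widetilde O}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
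\DeclareMathOperator{\polylog}{polylog}

\title{Approximating Worst-Case CSPs\\ at and Below the Spectral Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random $k$-ary constraint satisfaction problems (CSPs) on $n$ variables can be
strongly refuted in time $\exp(\tO(n^\delta))$ once they have about
$n^{1+(k/2-1)(1-\delta)}$ constraints. Worst-case CSPs remain hard to
approximate with as many as $n^{k-1}$ constraints. The known algorithms between
these densities need a random hypergraph, random signs, or spectral expansion.

We show that an upper bound on codegrees is enough. Suppose that, for every
$j<\lceil k/2\rceil$, at most an $(\ell/n)^j$ fraction of the constraints on any
variable contain any given $j$ other variables. We give a deterministic
approximation scheme for all such instances, with arbitrary predicates, that runs
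in time $\exp(\ell\cdot\polylog n)$. For even $k$ this is the trade-off between
density and time known for random instances. For example, every $4$-CSP on a
linear hypergraph with $\Omega(n^2)$ edges has a quasipolynomial-time
approximation scheme. The dependence on $\ell$ is essentially optimal under the
exponential time hypothesis.

The algorithm comes from a bound, tight up to logarithmic factors, on the
Gaussian width of the gradients of such instances. This bound also proves the
conjecture of Bhattacharya, Ganguly, Shao and Zhao on the Gaussian width of
arithmetic progression counts in its first open case, progressions of length four.
\end{abstract}

\tableofcontents

\section{Introduction}

Dense instances of constraint satisfaction problems are easy to approximate.
A $k$-ary CSP with $n$ variables and $\Omega(n^k)$ constraints has a
polynomial-time approximation scheme \cite{AKK99,FK99}. With $n^{k-\delta}$
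constraints and $\delta<1$, there is a scheme that runs in time
$\exp(\tO(n^{\delta}))$ \cite{FLP16}. Density alone gives nothing more: under the
exponential time hypothesis (ETH), instances with $n^{k-1}$ constraints require
nearly exponential time \cite{FLP16}.

Random instances become tractable much earlier. They can be strongly refuted in
polynomial time at the \emph{spectral threshold} of $\tO(n^{k/2})$ constraints
\cite{AOW15}. Raghavendra, Rao and Schramm \cite{RRS17} showed that time
$\exp(\tO(n^\delta))$ suffices at density $m/n=\tO(n^{(k/2-1)(1-\delta)})$, where
$m$ is the number of constraints. It has since emerged that either of the two
sources of randomness can be removed. If the signs are random, the hypergraph may
be arbitrary \cite{AGK21,GKM22}. If the hypergraph is random and at the spectral
threshold, the signs may be arbitrary \cite{dOT23}.

We ask what happens when both are removed. Some hypothesis is needed, because a
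hard sparse instance can be padded by attaching dummy variables to its
constraints in all possible ways. Padding creates small sets of variables that
lie in unusually many constraints. We will see that excluding such sets is enough.

\begin{definition}[Max $k$-CSP]
An instance has $n$ variables over an alphabet $[q]$ and a list of constraints.
Each constraint $e$ has an ordered tuple of $k$ distinct variables, a weight
$w_e\ge0$, and a payoff $P_e:[q]^k\to[0,1]$. We write
$\val(x)=\sum_e w_eP_e(x|_e)$, $\opt=\max_x\val(x)$ and $W=\sum_e w_e$. For a set
$Q$ of variables, $\deg(Q)$ is the total weight of the constraints that contain
all of $Q$.
\end{definition}

\begin{definition}[Spread instance]\label{def:spread}
Let $r=\lceil k/2\rceil$ and $1\le\ell\le n$. An instance is \emph{$\ell$-spread}
with respect to numbers $d_1,\dots,d_n>0$ if
\[
 \deg(Q)\le d_v\cdot(\ell/n)^{|Q|-1}
 \qquad\text{whenever } v\in Q \text{ and } |Q|\le r .
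\]
We write $\vol=\sum_v d_v$. Unless $d$ is specified, we take $d_v=\deg(\{v\})$,
so that $\vol=kW$.
\end{definition}

The condition involves only the hypergraph, and it can be checked by counting.
Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $k\ge3$ and $q\ge2$. There is a deterministic algorithm that, given
$\eps\in(0,1)$ and an instance of Max $k$-CSP that is $\ell$-spread with respect
to a given $d$, finds an assignment $x$ with
\[
 \val(x)\ge\opt-\eps\cdot\vol .
\]
Its running time is $\exp\big(O(\eps^{-4}\ell\log^5 n)\big)$ times a polynomial
in the input length.
\end{theorem}

The sparsest unweighted $\ell$-spread instances have about $n(n/\ell)^{r-1}$
constraints. For even $k$ and $\ell=n^\delta$, their density is
$n^{(k/2-1)(1-\delta)}$, the density in \cite{RRS17}. At $\ell=O(1)$ we obtain a
quasipolynomial-time scheme at the spectral threshold.

The smallest arities give a simple statement. Call an unweighted instance
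\emph{linear} if no two variables occur together in more than one constraint.
Taking $d_v=n$ and $\ell=1$ gives the following.

\begin{corollary}
For $k\in\{3,4\}$, the optimum of every linear instance of Max $k$-CSP can be
approximated within $\eps n^2$ in time $\exp(O(\eps^{-4}\log^5n))$.
\end{corollary}

This covers, for example, every CSP whose hypergraph is a Steiner system with
blocks of size four. We do not know of an earlier quasipolynomial-time scheme
for this class.

\begin{remark}
The output of Theorem~\ref{thm:main} certifies that $\opt\le\val(x)+\eps\vol$. So
the algorithm strongly refutes \emph{every} spread instance that is far from
satisfiable. By a Chernoff bound, a random hypergraph with $n(n/\ell)^{r-1}$ edges
is $O(\ell\log n)$-spread with high probability when $\ell=o(n/\log n)$. For even
$k$ we therefore recover the running time of \cite{RRS17}, up to logarithmic
factors in the exponent, and now for all choices of signs.
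\end{remark}

The dependence on $\ell$ cannot be improved by a polynomial factor.

\begin{proposition}\label{prop:hard}
Assume ETH. For every $k\ge3$ there are $q$ and $\eps>0$ with the following
property. For all $\delta,c\in(0,1)$, no algorithm approximates $\opt$ within
$\eps W$ in time $\exp(\ell^{1-c})$ on $\ell$-spread instances with
$\ell=\Theta(n^\delta)$.
\end{proposition}

\subsection*{Gaussian width of gradients}

Theorem~\ref{thm:main} follows from a geometric fact: a spread instance has few
essentially different gradients. The complexity of the set of gradients is also
the central quantity in nonlinear large deviations \cite{CD16,Eld18}. There it is
measured by the \emph{Gaussian width} $\omega(K)=\E\sup_{f\in K}\ip{g,f}$, where
$g$ is a standard Gaussian vector.

\begin{definition}[Spread tensor]\label{def:tensor}
A tensor $T:[n]^k\to\R$ is \emph{$\ell$-spread} with respect to $d$ if, for all
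$J\subseteq[k]$ with $|J|\le r$, all $i\in J$ and all $v_J\in[n]^J$,
\begin{equation}\label{eq:spread}
 \sum_{v_{[k]\setminus J}}|T(v)|\le d_{v_i}\,(\ell/n)^{|J|-1}.
\end{equation}
Its \emph{gradient set} $\cG(T)\subseteq\R^n$ consists of the vectors $f$ with
\[
 f_u=d_u^{-1/2}\sum_{v_2,\dots,v_k}T(u,v_2,\dots,v_k)\,x^2_{v_2}\cdots x^k_{v_k},
 \qquad x^2,\dots,x^k\in[-1,1]^n .
\]
\end{definition}

\begin{theorem}\label{thm:grad}
Fix $k\ge 3$, and let $T$ be $\ell$-spread.
\begin{enumerate}
\item[(a)] $\omega(\cG(T))=O\big(\sqrt{\ell\cdot\vol}\,\log^{7/2}n\big)$.
\item[(b)] For every $\lambda\in(0,1]$, one can compute in deterministic time
$\exp(O(\lambda^{-2}\ell\log^5n))$ a list of vectors that contains a point within
Euclidean distance $\lambda\sqrt{\vol}$ of each $f\in\cG(T)$.
\end{enumerate}
\end{theorem}

Part (a) is tight up to the logarithm. Take $d\equiv1$ and let $T$ consist of
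$\ell$ disjoint constant blocks of side $n/\ell$. Then $\cG(T)$ contains every
$\pm1$ vector that is constant on blocks, so its width is $\Omega(\sqrt{\ell n})$.

Let $F_k(x)=\sum x_ax_{a+h}\cdots x_{a+(k-1)h}$, where the sum is over the
progressions with $k$ distinct terms in $[n]$ or in $\mathbb Z/n\mathbb Z$. Let
$\omega_k(n)$ be the Gaussian width of $\{\nabla F_k(x)/n: x\in[0,1]^n\}$.
Bhattacharya, Ganguly, Shao and Zhao \cite{BGSZ20} showed that
$\omega_3(n)=\Theta(\sqrt{n\log n})$. They conjectured that $\omega_k(n)$ has order
$\sqrt n$, up to logarithmic factors, for every $k$. Bri\"et and Gopi \cite{BG20}
proved the bound $\tO(n^{1-1/(2\lceil (k-1)/2\rceil)})$. For even $k$, the later
methods for locally decodable codes with an odd number of queries
\cite{AGKM23,BC24,BHKL24,JM25} correspond to the exponent $1-1/(k-1)$. At $k=4$
these exponents are $3/4$ and $2/3$.

\begin{corollary}\label{cor:ap}
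We have $\omega_4(n)=O(\sqrt n\log^{7/2}n)$. More generally,
$\omega_k(n)=O(n^{1-1/(k-2)}\log^{7/2}n)$ for every even $k\ge4$.
\end{corollary}

This proves the conjecture for $k=4$. It remains open for $k\ge5$, and for odd $k$
we do not improve on \cite{BG20}. Theorem~\ref{thm:main} also has two
limitations. For odd $k$ its quasipolynomial regime begins at $n^{(k+1)/2}$
constraints rather than $n^{k/2}$. We also do not know whether polynomial time is
possible when $\ell=O(1)$.

\paragraph{Techniques.}
The key idea of \cite{RRS17} is to pass to a tensor power and average over
permutations of the factors. The averaging fixes every vector $x^{\otimes L}$ and
shrinks everything else, and the gain is measured by the trace of a high power.
In \cite{RRS17} this shows that a random tensor has no large values.

A worst-case tensor may have large values, so we use the same two steps to
\emph{describe} them. Fixing all but two arguments of the tensor leaves a matrix
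$A$ that depends on the unknown assignment. Symmetrization gives an estimator for
$A$ that uses few copies of the assignment. The estimator is too noisy to describe
$A$ itself. However, a product of $O(\log n)$ copies of it estimates a high power
of $A$ with constant relative variance. It follows that the top singular space of
$A$ is close to a member of a short list that does not depend on the assignment.

\subsection{Related work}

\emph{Approximation schemes.}
Beyond \cite{AKK99,FK99,FLP16}, Alev, Jeronimo and Tulsiani \cite{AJT19} gave
schemes for CSPs on high-dimensional expanders, and more generally on hypergraphs
whose swap walks have small threshold rank. In a linear $4$-uniform hypergraph any
two vertices of an edge determine the rest, so these walks have large threshold
rank. The scheme of d'Orsi and Trevisan \cite{dOT23} allows adversarial signs at
density $n^{k/2}$ but needs a random hypergraph. The algorithms of
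\cite{AGK21,GKM22,GHKM23} allow any hypergraph but need random signs or random
noise. Covering arguments give quasipolynomial algorithms for certain operator
norms \cite{BH15}. Recently they have been applied to general polynomials, where
for CSPs they give additive error $\eps n^k$ \cite{BCCF26}.

\emph{Sources of our tools.}
Symmetrized tensor powers were found independently of \cite{RRS17} by Bhattiprolu,
Guruswami and Lee \cite{BGL17}. They were later recast as Kikuchi matrices
\cite{WEM19,GKM22}. Encoding an assignment as a tensor power of a unit vector goes
back to Kerenidis and de Wolf \cite{KdW04}, and \cite{BG20} used tensor powers to
bound Gaussian width.

The closest predecessor of our product of estimators is the long chain method of
Kothari and Manohar \cite{KM24a,KM24b} for locally correctable codes, which was
analyzed with second moments by Yankovitz \cite{Yan24}. That method follows
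constraints that a codeword satisfies exactly or almost exactly. Our chains go
back and forth so as to compute a power of $AA^\top$. They therefore apply to every
assignment, however many constraints it violates.

We also use three standard devices: describing a quantum state by a short sequence
of updates \cite{Aar05,AK16}, enumerating a low-dimensional subspace \cite{ABS15},
and assigning variables one block at a time \cite{GGR98}. The upper tail problem
that motivated \cite{BGSZ20} has since been solved by other means \cite{HMS22},
which do not bound the Gaussian width.

\subsection{Organization}
Section~\ref{sec:ideas} explains the argument for $4$-XOR on a linear hypergraph.
Section~\ref{sec:grad} proves Theorem~\ref{thm:grad} and Corollary~\ref{cor:ap}.
Section~\ref{sec:csp} proves Theorem~\ref{thm:main} and
Proposition~\ref{prop:hard}. Two general matrix lemmas are proved in
Appendix~\ref{app:facts}.

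\subsection{Preliminaries}
All vectors and matrices are real, and $n\ge2$. For a matrix, $\|\cdot\|$ is the
operator norm, $\|\cdot\|_F$ the Frobenius norm and $\|\cdot\|_t$ the Schatten
$t$-norm. Projections are orthogonal. Implied constants may depend on $k$ and $q$.
Throughout,
\[
 \theta=\ell/n,\qquad p=\lceil\log_2n\rceil+7 .
\]
We describe algorithms in exact arithmetic, with spectral decompositions as a
primitive. Each approximation below has constant-factor slack, so a number of bits
polynomial in the input length and the matrix dimensions suffices.

\section{Main Ideas: Linear $4$-XOR Instances}\label{sec:ideas}

This section is informal, and the later proofs do not depend on it. Consider a
linear $4$-partite hypergraph with $n$ vertices in each part. Let $T(u,c,a,b)$ be
$\pm1/n$ on its edges and $0$ elsewhere. We want to maximize
$\sum T(u,c,a,b)\,w_uz_cx_ay_b$ over sign vectors $w,z,x,y$.

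\paragraph{From optimization to covering.}
Given $z,x,y$, the best $w$ is the sign pattern of
\[
 f=Az,\qquad\text{where}\quad A_{uc}=\sum_{a,b}T(u,c,a,b)\,x_ay_b .
\]
An approximation to $f$ gives a nearly best $w$. So if a short list approximates
every possible $f$, we can guess good values for the four parts one after another.

By linearity $|A_{uc}|\le1/n$, so $\|A\|_F\le1$. Hence $f$ lies within
$\lambda\sqrt n$ of the span of the top $1/\lambda^2$ left singular vectors of $A$.
The difficulty is that this span depends on the $2n$ unknown bits $x,y$.

\subsection{Estimating the matrix by symmetrization}

We will use the following principle (Lemma~\ref{lem:net}). Suppose that a vector
has coordinates $\ip{\Psi,O_\alpha\Psi}$, where the $O_\alpha$ are known symmetric
$N\times N$ matrices and $\Psi$ is an unknown unit vector. Suppose also that the
\emph{second moment} $\sum_\alpha\|O_\alpha\Psi\|^2$ is comparable to the squared
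length of the vector. Then $O(\log N\log n)$ bits describe the vector up to a small
relative error.

Put $\phi=(x,y)/\sqrt{2n}$. Each product $x_ay_b$ is a quadratic form in $\phi$.
Let that form act on one factor of $\psi=\phi^{\otimes L}$, and average over
permutations of the factors. Summing against $T$ gives matrices $\hat A_{uc}$ with
$\ip{\psi,\hat A_{uc}\psi}=A_{uc}$. The averaging divides the variance by $L$:
\[
 \sum_{u,c}\|\hat A_{uc}\psi\|^2\le\|A\|_F^2+2n/L .
\]
To apply the principle to $A$ we would need $L\approx n$, which is useless.

\subsection{Taking a high power}

The noise has squared Frobenius norm about $n/L$, but it is evenly distributed. In
the operator norm its row and column variances are only $O(1/L)$. This is where we
use the bound on codegrees.

A high power is sensitive to the operator norm. Let $X=AA^\top A\cdots$, with
$p\approx\log n$ factors, and estimate each factor on its own block of $L$ copies
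of $\phi$. H\"older's inequality bounds the second moment by
\[
 \big(\|A\|_{2p}^2+O(1/L)\big)^p,
 \qquad\text{while}\qquad \|X\|_F^2=\|A\|_{2p}^{2p}.
\]
If $\|A\|\ge\lambda$, these are comparable as soon as $L\approx p/\lambda^2$. So
$X$ has a description of length $\lambda^{-2}\polylog n$.

\subsection{Removing the top singular space}

An approximation to $X$ reveals most of the top singular space of $A$, though
perhaps not all of it. We project away what has been found and repeat. Each round
reduces $\|\cdot\|_{2p}^{2p}$ by a constant factor, so $O(\log n)$ rounds halve the
operator norm. Only constant relative accuracy is needed in any round. This keeps
the total cost at $\lambda^{-2}\polylog n$, and the exponent $2$ here is what
yields the sharp Gaussian width.

\section{Gradients of Spread Tensors}\label{sec:grad}

We will use \eqref{eq:spread} only for $i\in\{1,2\}$. This lets us assume that $k$
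is even. Indeed, if $k$ is odd, replace $T$ by $T'(v,v_{k+1})=T(v)/n$. This leaves
$r$ unchanged, and it preserves \eqref{eq:spread} for $i\in\{1,2\}$ because
$1/n\le\theta$. Taking $x^{k+1}$ to be all ones shows that $\cG(T)\subseteq\cG(T')$.

So let $k=2s+2$ and $r=s+1$. Write the indices of $T$ as $(u,c,a,b)$ with
$a,b\in[n]^s$, and set $\bar T(u,c,a,b)=T(u,c,a,b)/\sqrt{d_ud_c}$. An \emph{input}
$\xi$ is a tuple of vectors $x^1,\dots,x^s,y^1,\dots,y^s\in[-1,1]^n$. Define
\[
 A(\xi)_{uc}=\sum_{a,b}\bar T(u,c,a,b)\prod_{i=1}^s x^i_{a_i}y^i_{b_i}.
\]
Every $f\in\cG(T)$ has the form
\begin{equation}\label{eq:Az}
 f=A(\xi)z\qquad\text{with}\qquad\|z\|\le\sqrt{\vol}.
\end{equation}
The main theorem of this section says that few subspaces capture all the matrices
$A(\xi)$.

\begin{theorem}\label{thm:subspaces}
There are families $\cU_0=\{0\},\cU_1,\cU_2,\dots$ of projections on $\R^n$ with
the following properties.
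\begin{enumerate}
\item Each member of $\cU_j$ has rank $O(4^j\ell\log n)$.
\item The size of $\cU_j$, and the time to compute it, are at most
$\exp(O(4^j\ell\log^5n))$.
\item For every input $\xi$ there are $U_0\preceq U_1\preceq\cdots$ with
$U_j\in\cU_j$ and $\|(I-U_j)A(\xi)\|\le2^{-j}$.
\end{enumerate}
\end{theorem}

We construct the families in Section~\ref{sec:construct} and deduce
Theorem~\ref{thm:grad} in Section~\ref{sec:width}. The variance bound on which the
construction rests is proved in Section~\ref{sec:variance}.

We begin with the only lemma that uses spreadness. For $J\subseteq[s]$ and
$\alpha\in[n]^J$, define the $n\times n$ matrix
\[
 M_{J,\alpha}(u,c)=\sum_{a:\,a_J=\alpha}\ \sum_b\ \bar T(u,c,a,b)
 \prod_{i\notin J}x^i_{a_i}\prod_{i=1}^s y^i_{b_i}.
\]
For $J=\emptyset$ this is $A(\xi)$.

\begin{lemma}\label{lem:schur}
For every input $\xi$ and every $J\subseteq[s]$,
\[
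 \sum_\alpha M_{J,\alpha}M_{J,\alpha}^\top\preceq\theta^{|J|}I,
 \qquad
 \sum_\alpha M_{J,\alpha}^\top M_{J,\alpha}\preceq\theta^{|J|}I .
\]
The same holds with the roles of $(a,x)$ and $(b,y)$ exchanged. Moreover,
$\|A(\xi)\|\le1$ and $\|A(\xi)\|_F^2\le\ell$.
\end{lemma}

\begin{proof}
Let $t_\alpha(u,c)=\sum_{a:\,a_J=\alpha}\sum_b|T(u,c,a,b)|$. Since $|J|+1\le r$,
condition \eqref{eq:spread} gives
\[
 \sum_u t_\alpha(u,c)\le d_c\theta^{|J|},\qquad
 \sum_{\alpha,c}t_\alpha(u,c)\le d_u .
\]
For $h\in\R^n$, the Cauchy--Schwarz inequality then gives
\[
 \sum_\alpha\|M_{J,\alpha}^\top h\|^2
 \le\sum_{\alpha,c}\frac1{d_c}\Big(\sum_ut_\alpha(u,c)\Big)
 \Big(\sum_ut_\alpha(u,c)\frac{h_u^2}{d_u}\Big)
 \le\theta^{|J|}\|h\|^2 .
\]
The other three inequalities follow by exchanging $u$ with $c$, or $a$ with $b$.
The case $J=\emptyset$ gives $\|A(\xi)\|\le1$.

Finally, let $t(u,c)=\sum_{a,b}|T(u,c,a,b)|$. Since $r\ge2$, we have
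$t(u,c)\le\theta d_c$. Hence
\[
 \|A(\xi)\|_F^2\le\sum_{u,c}\frac{t(u,c)^2}{d_ud_c}
 \le\theta\sum_{u}\frac{\sum_c t(u,c)}{d_u}\le\theta n=\ell. \qedhere
\]
\end{proof}

\subsection{Constructing the subspaces}\label{sec:construct}

For a projection $U$ and an input $\xi$, put
\[
 B=(I-U)A(\xi),\qquad
 X=\underbrace{BB^\top BB^\top\cdots}_{p\text{ factors}},\qquad
 \Phi_\xi(U)=\|X\|_F^2=\|B\|_{2p}^{2p}.
\]
The singular values of $X$ are the $p$th powers of those of $B$, and
$XX^\top=(BB^\top)^p$. We need two ingredients. The first is an estimator for $X$.

\begin{proposition}\label{prop:est}
Given a projection $U$ and $\lambda\in(0,1]$, one can compute in time $\poly(N)$
matrices $O_{uv}\in\R^{N\times N}$ for $u,v\in[n]$, where
$\log N=O(\lambda^{-2}\ell\log^3n)$, with the following property. For every input
$\xi$ with $\|B\|\ge\lambda$, there is a unit vector $\Psi$ such that
$\ip{\Psi,O_{uv}\Psi}=X_{uv}$ for all $u,v$, and
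\[
 \sum_{u,v}\|O_{uv}\Psi\|^2\le e\,\Phi_\xi(U),\qquad
 \sum_{u,v}\|O_{uv}^\top\Psi\|^2\le e\,\Phi_\xi(U).
\]
\end{proposition}

The second ingredient turns an estimator into a list. We prove it in
Appendix~\ref{app:facts}.

\begin{lemma}\label{lem:net}
Let $O_1,\dots,O_D\in\R^{N\times N}$, $\Lambda>0$ and $\eta\in(0,1)$. In
deterministic time $\poly(N)\cdot(2D)^{O(\eta^{-4}\log 2N)}$ one can compute a list
of vectors in $\R^D$ with the following property. If $\Psi$ is a unit vector with
$\sum_\alpha\|O_\alpha\Psi\|^2\le\Lambda$ and
$\sum_\alpha\|O_\alpha^\top\Psi\|^2\le\Lambda$, then the list contains a point within
distance $\eta\sqrt\Lambda$ of $(\ip{\Psi,O_\alpha\Psi})_{\alpha\in[D]}$.
\end{lemma}

\begin{algorithm}[Refining a projection]\label{alg:refine}~\\
\textbf{Input:} A projection $U$ and a scale $\lambda\in(0,1]$.
\begin{enumerate}
\item Form the matrices $O_{uv}$ of Proposition~\ref{prop:est}.
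\item For $i=1,\dots,3p$, apply Lemma~\ref{lem:net} to them with
$\Lambda=e\,2^i\lambda^{2p}$ and $\eta=1/24$. View the resulting vectors as
$n\times n$ matrices.
\item Let $R=\lceil4\ell/\lambda^2\rceil$. For each matrix $Z$ obtained, let $V$
project onto the top $R$ left singular vectors of $(I-U)Z$, omitting those with
singular value zero.
\end{enumerate}
\textbf{Output:} The projection $U$ and all the projections $U+V$.
\end{algorithm}

The range of $V$ is orthogonal to that of $U$, so $U+V$ is indeed a projection. The
running time and the number of outputs are $\exp(O(\lambda^{-2}\ell\log^4n))$. Note
that the algorithm does not see $\xi$.

\begin{lemma}\label{lem:progress}
If $\lambda<\|(I-U)A(\xi)\|\le2\lambda$, then some output $U'$ of
Algorithm~\ref{alg:refine} satisfies $\Phi_\xi(U')\le\Phi_\xi(U)/8$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_\xi(U)$. Since $n\le2^p$,
\begin{equation}\label{eq:range}
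 \lambda^{2p}<\Phi\le n(2\lambda)^{2p}\le8^p\lambda^{2p}.
\end{equation}
So one of the values tried in step 2 satisfies $e\Phi\le\Lambda<2e\Phi$. By
Proposition~\ref{prop:est} and Lemma~\ref{lem:net}, the corresponding list contains
a matrix $Z$ with
\[
 \|Z-X\|_F\le\frac{\sqrt{2e\Phi}}{24}\le\frac{\sqrt\Phi}{10}.
\]
Since $(I-U)X=X$, the matrix $Z'=(I-U)Z$ is at least as close to $X$.

By Lemma~\ref{lem:schur}, $\|B\|_F^2\le\ell$. So at most $R$ singular values of $B$
exceed $\lambda/2$. Hence there is a matrix $X_R$ of rank at most $R$ with
\[
 \|X-X_R\|_F^2\le n(\lambda/2)^{2p}\le2^{-p}\lambda^{2p}\le\Phi/100 .
\]
The matrix $VZ'$ is a best approximation to $Z'$ of rank at most $R$. Therefore
$\|(I-V)Z'\|_F\le\|Z'-X_R\|_F\le0.2\sqrt\Phi$, and so
$\|(I-V)X\|_F\le0.3\sqrt\Phi$.

Let $U'=U+V$ and $Q=I-U'$. Then $QA(\xi)=QB$ and $Q=Q(I-V)$. Choose an orthonormal
basis $(h_i)$ of the range of $Q$ that consists of eigenvectors of $QBB^\top Q$. By
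Jensen's inequality,
\[
 \Phi_\xi(U')=\sum_i\ip{h_i,BB^\top h_i}^p
 \le\sum_i\ip{h_i,(BB^\top)^ph_i}
 =\|QX\|_F^2\le0.09\,\Phi . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspaces}]
To obtain $\cU_j$, start from $\cU_{j-1}$ and perform $p$ rounds. In each round,
apply Algorithm~\ref{alg:refine} with $\lambda=2^{-j}$ to every projection in the
current family, and take the union of the outputs.

These rounds increase the rank by $O(p4^j\ell)$. They increase the logarithm of the
size of the family by $O(p4^j\ell\log^4n)$. Summing the geometric series over $j$
gives the first two properties.

For the third, fix $\xi$. The case $j=0$ is $\|A(\xi)\|\le1$. Suppose that $U_{j-1}$
has been found, and let $\lambda=2^{-j}$. Starting from $U=U_{j-1}$, in each round
keep $U$ if $\|(I-U)A(\xi)\|\le\lambda$. Otherwise move to the output given by
Lemma~\ref{lem:progress}. Enlarging $U$ cannot increase the norm, so it stays at
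most $2\lambda$.

If we ever keep $U$, we are done. If we move in all $p$ rounds, then
\eqref{eq:range} shows that the final projection has $\Phi_\xi(U)\le\lambda^{2p}$.
This again gives $\|(I-U)A(\xi)\|\le\lambda$.
\end{proof}

\subsection{Gaussian width and covering}\label{sec:width}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
(a) Let $j_0=\lceil\frac12\log_2n\rceil$. Fix $\xi$, write $A=A(\xi)$, and take the
projections $U_j$ from Theorem~\ref{thm:subspaces}. They are nested, so
$U_j-U_{j-1}=(I-U_{j-1})U_j$. Thus for every $g\in\R^n$,
\begin{align*}
 \|A^\top g\|
 &\le\sum_{j=1}^{j_0}\|A^\top(I-U_{j-1})U_jg\|+\|A^\top(I-U_{j_0})g\|\\
 &\le\sum_{j=1}^{j_0}2^{1-j}\max_{U\in\cU_j}\|Ug\|+\frac{\|g\|}{\sqrt n}.
\end{align*}
The last expression does not depend on $\xi$.

Now let $g$ be Gaussian. The function $g\mapsto\|Ug\|$ is $1$-Lipschitz and has mean
at most $\sqrt{\operatorname{rank}U}$. By Gaussian concentration,
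\[
 \E\max_{U\in\cU_j}\|Ug\|
 \le\max_{U\in\cU_j}\sqrt{\operatorname{rank}U}+\sqrt{2\ln|\cU_j|}
 =O\big(2^j\sqrt\ell\,\log^{5/2}n\big).
\]
Summing over $j$ gives $\E\sup_\xi\|A(\xi)^\top g\|=O(\sqrt\ell\log^{7/2}n)$.
Together with \eqref{eq:Az}, this proves (a).

(b) The set $\cG(T)$ lies in the ball of radius $\sqrt{\vol}$. If $\lambda<1/n$, a
grid in this ball with $(O(\sqrt n/\lambda))^n$ points is within the stated bound.

Otherwise, let $j$ be least with $2^{-j}\le\lambda/2$. For each $U\in\cU_j$, list a
grid that covers the ball of radius $\sqrt{\vol}$ in the range of $U$ to accuracy
$\frac\lambda2\sqrt{\vol}$. This takes $n^{O(\operatorname{rank}U)}$ points. By
\eqref{eq:Az}, every $f\in\cG(T)$ satisfies $\|f-Uf\|\le\frac\lambda2\sqrt{\vol}$ for
some $U\in\cU_j$. So the union of the grids is the required list.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ap}]
Let $T(v)=1/(kn)$ if $v$ is one of the progressions in $F_k$, and let $T(v)=0$
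otherwise. At most $n$ progressions have a prescribed term in a given position.
Prescribing the terms in positions $i<i'$ fixes $(i'-i)h$, which leaves at most $k$
progressions.

So $T$ is $\ell$-spread with $d\equiv1$ when $(\ell/n)^{r-1}=1/n$. For even $k$ this
means $\ell=n^{1-2/(k-2)}$. The vector $\nabla F_k(x)/(kn)$ is a sum of $k$ vectors,
one for each position. Each lies in the gradient set of a tensor obtained from $T$
by permuting positions. Gaussian width is subadditive, so
Theorem~\ref{thm:grad}(a) gives $\omega_k(n)=O(\sqrt{\ell n}\log^{7/2}n)$.
\end{proof}

\subsection{Bounding the variance of the symmetrized estimator}\label{sec:variance}

It remains to prove Proposition~\ref{prop:est}. Set
$L=\lceil8sp\ell/\lambda^2\rceil$.

\paragraph{One pair of coordinates.}
For $a,b\in[n]$, define a matrix on $(\R^{2n+1})^{\otimes L}$ by
\[
 E_{ab}=\frac{2n}{L}\sum_{t=1}^L
 I^{\otimes(t-1)}\otimes e_ae_{n+b}^\top\otimes I^{\otimes(L-t)} .
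\]
This is the average of $2n\,e_ae_{n+b}^\top\otimes I^{\otimes(L-1)}$ over all
permutations of the tensor factors. Given $x,y\in[-1,1]^n$, choose $\zeta$ so that
$\phi=(x,y,\zeta)/\sqrt{2n}$ is a unit vector, and let $\chi=\phi^{\otimes L}$. Then
$\ip{\chi,E_{ab}\chi}=x_ay_b$.

In $\ip{E_{ab}\chi,E_{a'b'}\chi}$ there are $L(L-1)$ terms in which the two matrices
act on different factors, and $L$ terms in which they act on the same factor. This
gives
\begin{equation}\label{eq:gram1}
 \ip{E_{ab}\chi,E_{a'b'}\chi}
 =\Big(1-\frac1L\Big)x_ay_b\,x_{a'}y_{b'}+\frac{2n}L\,\mathbf 1[a=a']\,y_by_{b'} .
\end{equation}
For the transposed matrices the same identity holds, with last term
$\frac{2n}L\mathbf 1[b=b']\,x_ax_{a'}$.

\paragraph{One matrix.}
Let $\chi_i$ be the vector built in this way from $x^i,y^i$, and let
$\psi=\chi_1\otimes\dots\otimes\chi_s$. Define
\[
 \hat A_{uc}=\sum_{a,b\in[n]^s}\bar T(u,c,a,b)\,
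 E_{a_1b_1}\otimes\dots\otimes E_{a_sb_s},
 \qquad
 \hat B_{uc}=\sum_{u'}(I-U)_{uu'}\hat A_{u'c}.
\]
These matrices do not depend on $\xi$, and $\ip{\psi,\hat B_{uc}\psi}=B_{uc}$.

Multiply \eqref{eq:gram1} over the $s$ factors and expand. Let $J$ be the set of
factors in which the second term is chosen. We obtain
\begin{equation}\label{eq:gram2}
 \ip{\hat B_{uc}\psi,\hat B_{u'c'}\psi}=\sum_{\nu}C_\nu(u,c)\,C_\nu(u',c'),
\end{equation}
where $\nu$ ranges over the pairs $(J,\alpha)$ with $J\subseteq[s]$ and
$\alpha\in[n]^J$, and
\[
 C_{(J,\alpha)}=\Big(1-\frac1L\Big)^{(s-|J|)/2}\Big(\frac{2n}L\Big)^{|J|/2}
 (I-U)M_{J,\alpha}.
\]
Write $C_0$ for the term with $J=\emptyset$. It equals $B$ times a scalar in $[0,1]$.
By Lemma~\ref{lem:schur}, the other terms satisfy
\begin{equation}\label{eq:noise}
 \sum_{\nu\ne0}C_\nu C_\nu^\top\preceq\kappa I,\qquad
 \sum_{\nu\ne0}C_\nu^\top C_\nu\preceq\kappa I,
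\end{equation}
where
\[
 \kappa=\sum_{J\neq\emptyset}\Big(\frac{2n\theta}{L}\Big)^{|J|}
 =\Big(1+\frac{2\ell}L\Big)^s-1\le\frac{4s\ell}L\le\frac{\lambda^2}{2p}.
\]

\paragraph{The power.}
Let $\hat B^{(j)}_{uv}=\hat B_{uv}$ for odd $j$, and $\hat B^{(j)}_{uv}=\hat B_{vu}$
for even $j$. Define
\[
 O_{u_0u_p}=\sum_{u_1,\dots,u_{p-1}}
 \hat B^{(1)}_{u_0u_1}\otimes\dots\otimes\hat B^{(p)}_{u_{p-1}u_p},
 \qquad \Psi=\psi^{\otimes p}.
\]
The dimension is $N=(2n+1)^{spL}$, so $\log N=O(\lambda^{-2}\ell\log^3n)$, and the
matrices can be computed in time $\poly(N)$. Since $\Psi$ is a product vector,
$\ip{\Psi,O_{uv}\Psi}=X_{uv}$. Applying \eqref{eq:gram2} in each of the $p$ factors,
\begin{equation}\label{eq:second}
 \sum_{u,v}\|O_{uv}\Psi\|^2
 =\sum_{\nu_1,\dots,\nu_p}\big\|C_{\nu_1}C_{\nu_2}^\top C_{\nu_3}\cdots\big\|_F^2 .
\end{equation}

We evaluate this sum from the right-hand end of the product. It equals $\Tr Y_p$,
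where $Y_0=I$, and each $Y_j$ is either $\sum_\nu C_\nu Y_{j-1}C_\nu^\top$ or
$\sum_\nu C_\nu^\top Y_{j-1}C_\nu$, according to the parity of $p-j$. Every $Y_j$ is
positive semidefinite. We claim that
\begin{equation}\label{eq:rec}
 \|Y_j\|_{p/j}\le\big(\|B\|_{2p}^2+2\kappa\big)\,\|Y_{j-1}\|_{p/(j-1)}
 \qquad(1\le j\le p),
\end{equation}
where $p/0$ means $\infty$. The two cases are symmetric, so consider the first.

Since $\frac1{2p}+\frac{j-1}p+\frac1{2p}=\frac jp$, H\"older's inequality for
Schatten norms gives
\[
 \|C_0Y_{j-1}C_0^\top\|_{p/j}\le\|B\|_{2p}^2\,\|Y_{j-1}\|_{p/(j-1)} .
\]
Let $H=\sum_{\nu\ne0}C_\nu Y_{j-1}C_\nu^\top$ be the remaining part of $Y_j$. By
\eqref{eq:noise} and Lemma~\ref{lem:contract},
\[
 \|H\|_{p/j}\le n^{1/p}\|H\|_{p/(j-1)}\le2\kappa\,\|Y_{j-1}\|_{p/(j-1)} .
\]
Adding the two bounds proves \eqref{eq:rec}.

Finally, $\|B\|_{2p}\ge\|B\|\ge\lambda$, so $2\kappa\le\|B\|_{2p}^2/p$. Iterating
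\eqref{eq:rec} gives
\[
 \sum_{u,v}\|O_{uv}\Psi\|^2=\|Y_p\|_1
 \le\Big(1+\frac1p\Big)^p\|B\|_{2p}^{2p}\le e\,\Phi_\xi(U).
\]
The matrices $O_{uv}^\top$ are given by the same formulas with each $E_{ab}$
transposed. The same argument, with $(a,x)$ and $(b,y)$ exchanged, bounds
$\sum_{u,v}\|O_{uv}^\top\Psi\|^2$. This proves Proposition~\ref{prop:est}. \qed

\section{Approximation for All Spread CSPs}\label{sec:csp}

\subsection{The approximation scheme}

For an assignment $x$, let $x^{v\to\sigma}$ be $x$ with the variable $v$ reset to
$\sigma$. Define the \emph{score matrix} $\Gamma(x)\in\R^{n\times q}$ by
\[
 \Gamma(x)_{v,\sigma}=d_v^{-1/2}\sum_{e\ni v}w_eP_e\big(x^{v\to\sigma}|_e\big).
\]

\begin{lemma}\label{lem:scores}
For an $\ell$-spread instance and $\lambda\in(0,1]$, one can compute in time
$\exp(O(\lambda^{-2}\ell\log^5n))$ a list that contains a matrix within Frobenius
distance $\lambda\sqrt{\vol}$ of every $\Gamma(x)$.
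\end{lemma}

\begin{proof}
For each position $i\in[k]$ and pattern $\tau\in[q]^k$, form a tensor as follows.
Its entry at a tuple is the sum of $w_eP_e(\tau)$ over the constraints $e$ on that
tuple. Then move position $i$ to the front. By Definition~\ref{def:spread}, this
tensor satisfies \eqref{eq:spread}.

Contract each remaining position $i'$ with the indicator vector of
$\{v:x_v=\tau_{i'}\}$. This gives a member of the gradient set. Column $\sigma$ of
$\Gamma(x)$ is the sum of these vectors over all pairs $(i,\tau)$ with
$\tau_i=\sigma$. So it suffices to apply Theorem~\ref{thm:grad}(b), with accuracy
$\lambda/(kq^k)$, to each of the $kq^k$ tensors, and to list all combinations.
\end{proof}

\begin{algorithm}[Approximating a spread CSP]\label{alg:csp}~\\
\textbf{Input:} An $\ell$-spread instance and $\eps\in(0,1)$.
\begin{enumerate}
\item Let $t=\lceil k^2/\eps\rceil$. Partition the variables into $V_1,\dots,V_t$ so
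that the constraints with two variables in the same part have total weight at most
$\binom k2W/t$. Delete these constraints.
\item Compute the list $\cL$ of Lemma~\ref{lem:scores} for the remaining instance,
with $\lambda=\eps/(4\sqrt t)$.
\item For every $(\Gamma^1,\dots,\Gamma^t)\in\cL^t$, form the assignment that gives
each $v\in V_i$ the least $\sigma$ maximizing $\Gamma^i_{v,\sigma}$.
\end{enumerate}
\textbf{Output:} The assignment of largest value among those formed.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A uniformly random partition meets the requirement of step 1 in expectation, so the
method of conditional expectations finds one. Since $W\le\vol/k$, the deleted weight
is at most $\eps\vol/2$. The remaining instance is still $\ell$-spread with respect
to $d$. Let $\val'$ and $\Gamma$ refer to this instance.

Let $x^{(0)}$ be an optimal assignment for the original instance. For $i=1,\dots,t$,
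choose $\Gamma^i\in\cL$ within $\lambda\sqrt{\vol}$ of $\Gamma(x^{(i-1)})$. Obtain
$x^{(i)}$ from $x^{(i-1)}$ by resetting the variables in $V_i$ as in step 3. Every
variable is reset once, so $x^{(t)}$ is one of the assignments that the algorithm
forms.

No remaining constraint has two variables in $V_i$. Hence
\[
 \val'(x^{(i)})-\val'(x^{(i-1)})
 =\sum_{v\in V_i}\sqrt{d_v}\,
 \Big(\Gamma(x^{(i-1)})_{v,x^{(i)}_v}-\Gamma(x^{(i-1)})_{v,x^{(i-1)}_v}\Big).
\]
Each difference would be nonnegative with $\Gamma^i$ in place of $\Gamma(x^{(i-1)})$.
So the sum is at least
\[
 -2\sum_{v\in V_i}\sqrt{d_v}\,\max_\sigma
 \big|\Gamma^i_{v,\sigma}-\Gamma(x^{(i-1)})_{v,\sigma}\big|
 \ \ge\ -2\lambda\sqrt{\vol}\,\Big(\sum_{v\in V_i}d_v\Big)^{1/2}.
\]
Summing over $i$ and applying Cauchy--Schwarz, the total loss is at most
$2\lambda\sqrt t\cdot\vol=\eps\vol/2$. Therefore
\[
 \val(x^{(t)})\ge\val'(x^{(t)})\ge\val'(x^{(0)})-\eps\vol/2\ge\opt-\eps\vol .
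\]
The number of assignments formed is
$|\cL|^t=\exp(O(t\lambda^{-2}\ell\log^5n))=\exp(O(\eps^{-4}\ell\log^5n))$.
\end{proof}

\subsection{Optimality of the running time}

We use the quasilinear PCP theorem of Dinur \cite{Din07} in the following form. There
are constants $q$ and $\gamma>0$ and a polynomial-time map from $3$-CNF formulas with
$M$ clauses to unweighted $2$-CSPs over $[q]$ with $M\polylog M$ variables and
constraints. Satisfiable formulas map to instances with $\opt=W$, and unsatisfiable
formulas map to instances with $\opt\le(1-\gamma)W$. Under ETH, satisfiability of
$3$-CNF formulas cannot be decided in time $2^{o(M)}$ \cite{IPZ01}. The reduction
below is a blow-up in the spirit of \cite{FLP16}, with a Reed--Solomon code in place
of a complete hypergraph.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Take such a $2$-CSP and discard its unused variables. Add to each constraint $k-2$
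new variables, which its payoff ignores. Call the result the base instance. It has
$\ell=M\polylog M$ variables.

Choose a prime $b\ge k$ with $b=\Theta(\ell^{1/\delta-1})$. Replace each base variable
$v$ by the variables $(v,y)$ for $y\in\mathbb F_b$. Then $n=\ell b$ and
$\ell=\Theta(n^\delta)$. For each base constraint on $(v_1,\dots,v_k)$ and each
polynomial $h$ over $\mathbb F_b$ of degree less than $r$, place the same payoff on
\[
 \big((v_1,h(1)),\dots,(v_k,h(k))\big).
\]

For uniformly random $h$, any $r$ of the values $h(i)$ are independent and uniform. So
if $v$ lies in $\Delta$ base constraints, then $(v,y)$ has degree $\Delta b^{r-1}$. Any
set of $j\le r$ variables that includes $(v,y)$ has degree at most $\Delta b^{r-j}$.
Since $1/b=\ell/n$, the new instance is $\ell$-spread.

The ratio $\opt/W$ is unchanged. Copying a base assignment shows that it does not
decrease. Conversely, given an assignment to the new instance, give each base variable
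$v$ the value of $(v,y_v)$, with the $y_v$ independent and uniform. Each payoff depends
on two positions and $r\ge2$, so the expected fraction of satisfied constraints is the
same in the two instances.

The reduction takes polynomial time. An algorithm with error $\gamma W/3$ and running
time $\exp(\ell^{1-c})$ would therefore decide satisfiability in time $2^{o(M)}$.
\end{proof}

\begin{thebibliography}{AGKM23}\small

\bibitem[Aar05]{Aar05} S.~Aaronson. Limitations of quantum advice and one-way
communication. \emph{Theory of Computing}, 2005.

\bibitem[ABI86]{ABI86} N.~Alon, L.~Babai, A.~Itai. A fast and simple randomized
parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 1986.

\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, D.~Steurer. Subexponential algorithms for
unique games and related problems. \emph{J. ACM}, 2015.

\bibitem[AGK21]{AGK21} J.~Abascal, V.~Guruswami, P.~Kothari. Strongly refuting all
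semi-random Boolean CSPs. \emph{SODA}, 2021.

\bibitem[AGKM23]{AGKM23} O.~Alrabiah, V.~Guruswami, P.~Kothari, P.~Manohar. A
near-cubic lower bound for 3-query locally decodable codes from semirandom CSP
refutation. \emph{STOC}, 2023.

\bibitem[AJT19]{AJT19} V.~L.~Alev, F.~G.~Jeronimo, M.~Tulsiani. Approximating
constraint satisfaction problems on high-dimensional expanders. \emph{FOCS}, 2019.

\bibitem[AK16]{AK16} S.~Arora, S.~Kale. A combinatorial, primal-dual approach to
semidefinite programs. \emph{J. ACM}, 2016.

\bibitem[AKK99]{AKK99} S.~Arora, D.~Karger, M.~Karpinski. Polynomial time approximation
schemes for dense instances of NP-hard problems. \emph{J. Comput. Syst. Sci.}, 1999.

\bibitem[AOW15]{AOW15} S.~Allen, R.~O'Donnell, D.~Witmer. How to refute a random CSP.
\emph{FOCS}, 2015.

\bibitem[BC24]{BC24} J.~Bri\"et, D.~Castro-Silva. On the threshold for Szemer\'edi's
theorem with random differences. \emph{Electron. J. Combin.}, 2024.

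\bibitem[BCCF26]{BCCF26} M.~Bernasconi, M.~Castiglioni, A.~Celli, G.~Farina. A unifying
framework for quasi-polynomial optimization of fixed-degree polynomials.
arXiv:2607.25693.

\bibitem[BG20]{BG20} J.~Bri\"et, S.~Gopi. Gaussian width bounds with applications to
arithmetic progressions in random settings. \emph{IMRN}, 2020.

\bibitem[BGL17]{BGL17} V.~Bhattiprolu, V.~Guruswami, E.~Lee. Sum-of-squares
certificates for maxima of random tensors on the sphere. \emph{RANDOM}, 2017.

\bibitem[BGSZ20]{BGSZ20} B.~Bhattacharya, S.~Ganguly, X.~Shao, Y.~Zhao. Upper tail
large deviations for arithmetic progressions in a random set. \emph{IMRN}, 2020.

\bibitem[BH15]{BH15} F.~Brand\~ao, A.~Harrow. Estimating operator norms using covering
nets. arXiv:1509.05065.

\bibitem[BHKL24]{BHKL24} A.~Basu, J.-T.~Hsieh, P.~Kothari, A.~Lin. Improved lower
bounds for all odd-query locally decodable codes. arXiv:2411.14361.

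\bibitem[CD16]{CD16} S.~Chatterjee, A.~Dembo. Nonlinear large deviations.
\emph{Adv. Math.}, 2016.

\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM},
2007.

\bibitem[dOT23]{dOT23} T.~d'Orsi, L.~Trevisan. A Ihara-Bass formula for non-Boolean
matrices and strong refutations of random CSPs. \emph{CCC}, 2023.

\bibitem[Eld18]{Eld18} R.~Eldan. Gaussian-width gradient complexity, reverse
log-Sobolev inequalities and nonlinear large deviations. \emph{GAFA}, 2018.

\bibitem[FK99]{FK99} A.~Frieze, R.~Kannan. Quick approximation to matrices and
applications. \emph{Combinatorica}, 1999.

\bibitem[FLP16]{FLP16} D.~Fotakis, M.~Lampis, V.~Paschos. Sub-exponential approximation
schemes for CSPs: from dense to almost sparse. \emph{STACS}, 2016.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, D.~Ron. Property testing and its
connection to learning and approximation. \emph{J. ACM}, 1998.

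\bibitem[GHKM23]{GHKM23} V.~Guruswami, J.-T.~Hsieh, P.~Kothari, P.~Manohar. Efficient
algorithms for semirandom planted CSPs at the refutation threshold. \emph{FOCS}, 2023.

\bibitem[GKM22]{GKM22} V.~Guruswami, P.~Kothari, P.~Manohar. Algorithms and
certificates for Boolean CSP refutation: smoothed is no harder than random.
\emph{STOC}, 2022.

\bibitem[HMS22]{HMS22} M.~Harel, F.~Mousset, W.~Samotij. Upper tails via high moments
and entropic stability. \emph{Duke Math. J.}, 2022.

\bibitem[IPZ01]{IPZ01} R.~Impagliazzo, R.~Paturi, F.~Zane. Which problems have strongly
exponential complexity? \emph{J. Comput. Syst. Sci.}, 2001.

\bibitem[JM25]{JM25} O.~Janzer, P.~Manohar. A $k^{q/(q-2)}$ lower bound for odd query
locally decodable codes from bipartite Kikuchi graphs. \emph{FOCS}, 2025.

\bibitem[KdW04]{KdW04} I.~Kerenidis, R.~de~Wolf. Exponential lower bound for 2-query
locally decodable codes via a quantum argument. \emph{J. Comput. Syst. Sci.}, 2004.

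\bibitem[KM24a]{KM24a} P.~Kothari, P.~Manohar. An exponential lower bound for linear
3-query locally correctable codes. \emph{STOC}, 2024.

\bibitem[KM24b]{KM24b} P.~Kothari, P.~Manohar. Exponential lower bounds for smooth
3-LCCs and sharp bounds for designs. \emph{FOCS}, 2024.

\bibitem[RRS17]{RRS17} P.~Raghavendra, S.~Rao, T.~Schramm. Strongly refuting random
CSPs below the spectral threshold. \emph{STOC}, 2017. arXiv:1605.00058.

\bibitem[WEM19]{WEM19} A.~Wein, A.~El~Alaoui, C.~Moore. The Kikuchi hierarchy and
tensor PCA. \emph{FOCS}, 2019.

\bibitem[Yan24]{Yan24} T.~Yankovitz. A stronger bound for linear 3-LCC. \emph{FOCS},
2024.

\end{thebibliography}

\appendix
\section{Two matrix lemmas}\label{app:facts}

The first lemma is standard. We include the short proof.

\begin{lemma}\label{lem:contract}
Suppose that $\sum_\nu C_\nu C_\nu^\top\preceq\kappa I$ and
$\sum_\nu C_\nu^\top C_\nu\preceq\kappa I$. Then for every $Y\succeq0$ and
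$t\in[1,\infty]$,
\[
 \Big\|\sum_\nu C_\nu YC_\nu^\top\Big\|_t\le\kappa\|Y\|_t .
\]
\end{lemma}

\begin{proof}
Let $(h_j)$ be an orthonormal eigenbasis of $Y$, and let $(h'_i)$ be one of
$\sum_\nu C_\nu YC_\nu^\top$. The eigenvalues of the second matrix are obtained from
those of $Y$ by applying the matrix $S_{ij}=\sum_\nu\ip{h'_i,C_\nu h_j}^2$. This matrix
is nonnegative, and its row and column sums are at most $\kappa$. By H\"older's
inequality, its norm on $\ell_t$ is at most $\kappa$.
\end{proof}

\subsection{From second moments to a short list}

The proof of Lemma~\ref{lem:net} applies the matrix multiplicative weights method
\cite{AK16} to a small family of truncated tests.

\begin{proof}[Proof of Lemma~\ref{lem:net}]
By scaling, assume that $\Lambda=1$. Replace each $O_\alpha$ by
$(O_\alpha+O_\alpha^\top)/2$. This preserves $y_\alpha=\ip{\Psi,O_\alpha\Psi}$ and the
bound $\sum_\alpha\|O_\alpha\Psi\|^2\le1$.

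Let $g$ be uniform on an explicit multiset of $O(D^2)$ vectors in $\{\pm1\}^D$ with
$4$-wise independent, unbiased coordinates \cite{ABI86}. Put
$G_g=\sum_\alpha g_\alpha O_\alpha$. Let $\tilde G_g$ be obtained from $G_g$ by clipping
its eigenvalues to $[-1/\eta,1/\eta]$.

\emph{Clipping has little effect.}
Clipping changes a real number $t$ by at most $\eta t^2/4$. Hence
$|\ip{\Psi,(G_g-\tilde G_g)\Psi}|\le\frac\eta4\|G_g\Psi\|^2$. By $4$-wise independence,
$\E_g\|G_g\Psi\|^4\le3(\sum_\alpha\|O_\alpha\Psi\|^2)^2\le3$. Therefore
\begin{equation}\label{eq:clip}
 \Big(\E_g\ip{\Psi,(G_g-\tilde G_g)\Psi}^2\Big)^{1/2}\le\eta/2 .
\end{equation}

\emph{A short description matches all the clipped tests.}
For symmetric $S$, let $\rho_S=e^S/\Tr e^S$. Put $\beta=\eta^2/4$. We claim that some
sum $S$ of at most $\beta^{-2}\ln N$ matrices of the form $\pm\beta\eta\tilde G_g$
satisfies
\begin{equation}\label{eq:match}
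 \big|\Tr(\rho_S\tilde G_g)-\ip{\Psi,\tilde G_g\Psi}\big|\le\eta/2
 \qquad\text{for all }g .
\end{equation}
Start from $S=0$, and consider the potential $\ln\Tr e^S-\ip{\Psi,S\Psi}$. It is always
nonnegative, and it starts at $\ln N$.

If \eqref{eq:match} fails, then some $H=\pm\eta\tilde G_g$ has $\|H\|\le1$ and
$\ip{\Psi,H\Psi}-\Tr(\rho_SH)>2\beta$. By the Golden--Thompson inequality and the bound
$e^t\le1+t+t^2$ for $|t|\le1$,
\[
 \ln\Tr e^{S+\beta H}-\ln\Tr e^S\le\ln\Tr(\rho_Se^{\beta H})
 \le\beta\Tr(\rho_SH)+\beta^2 .
\]
So replacing $S$ by $S+\beta H$ lowers the potential by at least $\beta^2$. This can
happen at most $\beta^{-2}\ln N$ times, which proves the claim.

\emph{The list.}
For every sum $S$ of this form, list the vector
$y^S=\E_g[\,g\cdot\Tr(\rho_S\tilde G_g)\,]$. There are $(2D)^{O(\eta^{-4}\log2N)}$ such
sums. The coordinates of $g$ are orthonormal random variables, so
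$y=\E_g[\,g\cdot\ip{\Psi,G_g\Psi}\,]$. For the sum $S$ in the claim, Bessel's
inequality together with \eqref{eq:clip} and \eqref{eq:match} gives
\[
 \|y-y^S\|\le
 \Big(\E_g\big(\ip{\Psi,G_g\Psi}-\Tr(\rho_S\tilde G_g)\big)^2\Big)^{1/2}\le\eta .
 \qedhere
\]
\end{proof}

\end{document}
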